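\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{lmodern,mathrsfs,amsmath,amssymb,microtype,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{terminology}{Terminology}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbf P}
\newcommand{\A}{\mathbf A}
\newcommand{\FF}{\mathbf F}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\EE}{\mathbf E}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sD}{\mathscr D}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\br}[1]{\langle#1\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\hgt}{ht}
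\title[Campana points with many hyperplanes or quadrics]
{Weak approximation for Campana points with many hyperplanes or quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider projective $n$-space over a number field, with a boundary made of
$n+r+1$ hyperplanes in general position or of $r$ transverse smooth quadrics,
all with coefficient $1/2$. Wei proved Campana weak approximation for $r=2$.
We prove it for every $r\geq3$ when $n\geq\min\{\binom r2,3r\}$.
For $r=3$ this is the whole log Fano range. For hyperplanes it suffices that
$n+1\geq(3-\frac1{200})r$.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies rational points at which many linear or quadratic forms
take squareful values. Let $k$ be a number field, and let
$D=\frac12\sum_iD_i$ be a divisor on $\PP^n_k$ of one of two kinds:
\begin{itemize}
\item[(H$_r$)] the $D_i$ are $n+r+1$ hyperplanes in general position;
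\item[(Q$_r$)] the $D_i$ are $r$ smooth quadrics with simple normal crossings.
\end{itemize}
Every $D_i$ is defined over $k$. Choose a finite set of places $S$, including
the archimedean ones, and a proper flat $\OO_S$-model of $\PP^n_k$, in which
$D_i$ has closure $\sD_i$. A rational point $x\notin\Supp D$ is an
\emph{$S$-Campana point} if none of the intersection multiplicities
$n_v(\sD_i,x)$, $v\notin S$, equals $1$. The pair satisfies \emph{Campana weak
approximation} if these points are dense in the product of the corresponding
local sets \cite{NS}.

The pair $(\PP^n,D)$ is log Fano exactly when $n\geq r$. Campana's conjecture
\cite{Cam11} then predicts that Campana points are potentially dense, and it
is natural to ask for weak approximation over $k$ itself. Nakahara and
Streeter \cite{NS} proved it for (H$_1$), and Mitankin, Nakahara and Streeter
\cite{MNS} for (Q$_1$). Wei \cite[Theorems~1.2 and~1.3]{Wei} proved it for
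(H$_2$) and (Q$_2$) with $n\geq2$, and later treated quadrics with hyperplane
boundary \cite{Wei2}.

The proofs in \cite{Wei} use twisted covers of $\PP^n$. For general $r$ these
are smooth intersections of $r$ quadrics in $N=n+r+1$ variables, and Wei's
argument applies whenever they satisfy weak approximation. For $r=3$, a
theorem of Skorobogatov \cite{Sko} supplies this when $n\geq8$. Over $\QQ$ the
circle method reaches the square-root barrier $N\geq4r+1$, that is,
$n\geq3r$. This is due to Cook \cite{Cook} for diagonal forms and to Kim and
Yeon \cite{KY} in general, after Rydin Myerson \cite{RM} had treated
$N\geq9r$.

Our first theorem does not require weak approximation on the covers. Like the
other two, it holds for every $k$, every $S$ and every model.

\begin{thm}\label{thm:small}
Let $D$ be of type \textup{(H$_r$)} or \textup{(Q$_r$)}, with $r\geq3$ and
$n\geq\binom r2$. Then $(\PP^n_k,D)$ satisfies Campana weak approximation.
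\end{thm}

In particular, the cases of $n+4$ hyperplanes and of three quadrics are
settled whenever they are log Fano. These include seven planes and three
quadrics in $\PP^3$, the largest log Fano boundaries of the two kinds in that
dimension. For $r=3,4,5,6$ the theorem needs $n\geq3,6,10,15$, whereas the
square-root barrier lies at $9,12,15,18$. For larger $r$ we have linear bounds.

\begin{thm}\label{thm:large}
Let $D$ be of type \textup{(H$_r$)} or \textup{(Q$_r$)}, with $n\geq3r$.
Then $(\PP^n_k,D)$ satisfies Campana weak approximation.
\end{thm}

\begin{thm}\label{thm:hyp}
Let $D$ be of type \textup{(H$_r$)}, with $r\geq4$ and
$n+1\geq(3-\frac1{200})r$. Then $(\PP^n_k,D)$ satisfies Campana weak
approximation.
\end{thm}

Thus one may take up to $\frac{799}{599}(n+1)$ hyperplanes in place of $n+3$.
The square-root barrier corresponds to the smaller constant $\frac43$.
We do not reach the whole log Fano range when $r\geq4$; the first case left
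open is $n=r=4$.

The covers, and the idea of repairing a point at the places where it meets the
boundary, come from \cite{Wei}. For Theorem~\ref{thm:small}, repeated
tangential projection gives curves of genus one through a given point, and we
move the point by the group law. Recurrence brings it back at the places of
approximation. At a place needing repair the cover degenerates to a cone, and
the moves reduce to explicit operations in a solvable group. Moving points
along curves of genus one is a standard tool for density questions; see
\cite{BT,DSW}.

For Theorem~\ref{thm:large} we carry the bound of Kim and Yeon over to number
fields. As in \cite{BGHM,KY}, quadratic exponential sums are controlled by
height functions on lattices. Theorem~\ref{thm:hyp} finds cancellation on the
minor arcs. It combines repeated Cauchy--Schwarz in the manner of Gowers
\cite{Gow} with mixing on horocycles in the manner of Venkatesh \cite{Ven}.
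After the preliminaries in Section~\ref{sec:prelim}, each theorem has its own
section.

\begin{terminology}
We denote by $\A$ the adeles of $k$, and by $\OO_v$, $\FF_v$, $\varpi_v$ the
valuation ring, residue field and a uniformizer at a finite place $v$.
Absolute values are normalized so that the product formula holds.
Throughout, $N=n+r+1$.
\end{terminology}

\section{Preliminaries}\label{sec:prelim}

Let $Q:E\to W$ be a quadratic map in characteristic different from $2$, and
let $B$ be the symmetric bilinear map with $B(y,y)=Q(y)$. We call $Q$
\emph{nonsingular}, and $Y=\{Q=0\}\subset\PP(E)$ \emph{smooth}, if
$B(y,\cdot)$ is onto for every nonzero geometric zero $y$. We say that $Y$ has
\emph{type} $(r,n)$ if $\dim W=r$ and $\dim E=n+r+1$.

Write $D_i=\{F_i=0\}$, and let $U\subset\PP^n$ be the complement of $\Supp D$
and of $\{x_0=0\}$. In case (H$_r$), let $b_1,\dots,b_N\in k^r$ be the columns
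of a matrix whose rows are a basis of the linear relations among the $F_i$.
By general position, any $r$ of the $b_i$ are independent. In case (Q$_r$),
let $b_1,\dots,b_r$ be the standard basis. For a vector $a$ representing a
point of $U$, put $a_i=F_i(a)$ and, in the two cases respectively,
\[
 Q_a(y)=\sum_ia_ib_iy_i^2,\qquad
 Q_a(x,y)=\sum_ib_i\bigl(a_iy_i^2-F_i(x)\bigr).
\]
Then $Y_a=\{Q_a=0\}$ is smooth of type $(r,n)$, by the Jacobian criterion.
The equations $F_i(x)=a_iy_i^2$ define a finite map $\pi_a:Y_a\to\PP^n$.
The point $P_a$ given by $y_i=1$, $x=a$ lies above $a$. Rescaling $a$ changes
$(Y_a,P_a,\pi_a)$ only by a linear isomorphism, and the normalization $x_0=1$
gives a family over $U$.

Suppose instead that $a$ lies on $D_i$ and on no other component. Then $Q_a$
does not involve $y_i$. In the space of the remaining coordinates,
\begin{equation}\label{eq:prime}
 Y_a'=\{Q_a=0\}\subset Y_a''=\{Q_a\equiv0\bmod b_i\}
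\end{equation}
are smooth of types $(r,n-1)$ and $(r-1,n)$, again by the Jacobian criterion.

Let $\CC_v\subset\PP^n(k_v)$ be the local Campana set. It is defined by
$n_v(\sD_i,x)\ne1$ for all $i$ when $v\notin S$, and is all of $\PP^n(k_v)$
when $v\in S$. It is open \cite[Lemma~2.1]{Wei}. Let $T\supseteq S$ be any
finite set so large that the following hold for $v\notin T$: the place $v$ is
odd; the model is $\PP^n_{\OO_v}$; the $F_i$ and $b_i$ are integral, and their
reductions have all the properties above; and some $\FF_v$-point lies off the
boundary. To prove Campana weak approximation, it suffices to prove the
following for all such $T$.
\begin{itemize}
\item[($*$)] Given nonempty open sets $V_v\subset U(k_v)$ for $v\in T$, some
point of $U(k)$ lies in $V_v$ for all $v\in T$ and in $\CC_v$ for all
$v\notin T$.
\end{itemize}
The rest of this section is the argument of \cite{Wei}, written for general $r$.

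\begin{lem}\label{lem:local}
Let $v\notin T$, and represent $a\in U(k_v)$ and $P\in Y_a(k_v)$ by primitive
vectors. Suppose that all $a_j$ are units, or that $a_i$ is the only nonunit
and $y_i(P)$ is a nonunit. Then $\pi_a(P)\in\CC_v$. Such a point $P$ exists
whenever at most one $a_j$ is a nonunit.
\end{lem}

\begin{proof}
The vector $x$ with $F_j(x)=a_jy_j^2$ is integral. If it reduced to zero, then
so would every $y_j$, which is impossible. Hence $n_v(\sD_j,x)$ is the
valuation of $a_jy_j^2$, which is even or at least $3$. For existence in the
second case, replace $y_i$ by $0$ in the reduction of $P_a$. This is a smooth
point of the reduction of $Y_a$, and Hensel's lemma lifts it.
\end{proof}

\begin{lem}\label{lem:codim}
Let $\sZ\subset\bigcup_i\sD_i\subset\PP^n_{\OO_T}$ be closed, with generic
fibre of codimension at least two in $\PP^n_k$. Given $V_v$ as in $(*)$, some
$a\in U(k)$ lies in every $V_v$ and reduces outside $\sZ$ at every $v\notin T$.
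\end{lem}

\begin{proof}
Take a rational point $a'$ in all $V_v$. It reduces into $\sZ$ at finitely
many places. Take a second rational point $a''$ which avoids $\sZ$ at these
places, such that the line through $a'$ and $a''$ misses $\sZ_k$. The closure
of this line meets $\sZ$ over finitely many places, and at each of them $a'$
or $a''$ avoids $\sZ$. Now use weak approximation on the line.
\end{proof}

\begin{prop}\label{prop:criterion}
If $Y_a$ satisfies weak approximation for every $a\in U(k)$, then $(*)$ holds.
\end{prop}

\begin{proof}
Choose $a$ by Lemma~\ref{lem:codim} with $\sZ=\bigcup_{i<j}\sD_i\cap\sD_j$.
Take $P\in Y_a(k)$ close to $P_a$ at $T$, and close to the points of
Lemma~\ref{lem:local} at the finitely many other places where $a$ meets the
boundary. By that lemma, $\pi_a(P)$ is as required.
\end{proof}

\section{Small dimension}\label{sec:small}

\subsection{Tangential projection}
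Let $Y=\{Q=0\}$ be smooth of type $(r,n)$ over a field $K$, and let
$P\in Y(K)$. The map induced by $Q$ on $\mathrm T_P=\ker B(P,\cdot)/KP$ is the
\emph{second fundamental form} at $P$. For a one-dimensional subspace
$\lambda\subset W$, put
\[
 Y_\lambda=\{y\in\PP(E/KP):B(P,y)\in\lambda,\ Q(y)\in\lambda\}.
\]
Inside the linear space defined by the first condition, $Y_\lambda$ has type
$(r-1,n-r+1)$. This change of type preserves the inequality $n\geq\binom r2$.
After identifying $\lambda$ with $K$, the formula
\begin{equation}\label{eq:rho}
 \rho(y)=Q(y)P-2B(P,y)y
\end{equation}
defines a map from $Y_\lambda$ to $Y$ wherever it is nonzero. If
$u\in\PP(\mathrm T_P)$ and $Q(u)$ spans $\lambda$, then $u\in Y_\lambda$ and
$\rho(u)=P$. If $P'\in Y$ and $B(P,P')$ spans $\lambda$, then the class $u$ of
$P'$ lies in $Y_\lambda$ and $\rho(u)=P'$.

\begin{lem}\label{lem:free}
Let $K$ be algebraically closed of characteristic zero, and let $H\subset Y$
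be a smooth irreducible hypersurface section. The second fundamental form of
$Y$ at a general point of $H$ is nonsingular.
\end{lem}

\begin{proof}
A zero $u\in\PP(\mathrm T_P)$ is a line $L\subset Y$ through $P$. The sequence
\[
 0\to N_{L/Y}\to\OO_L(1)^{N-2}\to\OO_L(2)^r\to0
\]
shows that $B(u,\cdot):\mathrm T_P\to W$ is onto exactly when
$H^1(N_{L/Y}(-1))=0$, that is, when $L$ is free. The nonfree lines sweep out a
proper closed subset $Z\subset Y$ \cite[II.3]{Kol}. Suppose $H\subset Z$.
Then $H$ is the only component of $Z$ through a general $P\in H$, so $H$
contains a line $L\ni P$ which is not free on $Y$. Since $P$ is general, $L$
is free on $H$. But $N_{L/Y}$ is an extension of the ample bundle $\OO_L(H)$
by $N_{L/H}$, so $L$ is free on $Y$, a contradiction.
\end{proof}

\subsection{Towers and successors}
From now on $\mu$ denotes an integer with $\mu\equiv1\pmod4$ and $\mu\neq1$.
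On a smooth curve $C$ of type $(2,1)$, with hyperplane class $h$, the linear
equivalence
\[
 m_\mu(c)\sim c+\tfrac14(\mu-1)(4c-h)
\]
defines a morphism $m_\mu:C\to C$ of degree $\mu^2>1$.

Let $r\geq2$ and $n\geq\binom r2$. We define a \emph{tower} at $(Y,P)$ by
induction on $r$. It comes with a pointed curve $(C,c)$ of type $(2,1)$, and a
map $\gamma:C\dashrightarrow Y$ defined at $c$ with $\gamma(c)=P$.
\begin{itemize}
\item If $r=2$, a tower is a linear space $\PP^3\ni P$ meeting $Y$ in a smooth
curve $C$. Here $c=P$ and $\gamma$ is the inclusion.
\item If $r\geq3$, a tower consists of $u\in\PP(\mathrm T_P)$ such that $Q(u)$
spans a line $\lambda$ with $Y_\lambda$ smooth, and of a tower at
$(Y_\lambda,u)$. We compose the map of the latter with $\rho$.
\end{itemize}
For $r\geq3$ we also use pairs $(P,P')$ of points of $Y$ such that $B(P,P')$
spans a line $\lambda$ with $Y_\lambda$ smooth. A \emph{tower at the pair} is
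a tower at $(Y_\lambda,u)$, where $u$ is the class of $P'$. Composing with
$\rho$ now gives $\gamma(c)=P'$.

In either case we call $\gamma(m_\mu(c))$ the \emph{$\mu$-successor}. We
regard it as defined if \eqref{eq:rho} is nonzero each time it is applied.
These constructions work in families over any base on which $2$ is invertible.
The scheme of towers is obtained from the base by repeatedly taking Grassmann
bundles and open subsets. Hence it is smooth over the base, and its nonempty
fibres are rational varieties. The successor is a morphism on the open subset
where it is defined.

\subsection{Degeneration to a cone}
Let $r\geq3$ and $n\geq\binom r2$. Let $\Phi$ be a system of $r-1$ quadratic
forms on an $n$-dimensional space $\Theta$. For $\xi\in\Theta$, the variety
\[
 Z_\xi=\{[\xi':\zeta]:\Phi(\xi')=\zeta^2\Phi(\xi)\}\subset\PP^n
\]
has type $(r-1,n-r+1)$ and contains $[\xi:1]$. Let $\cE_\mu$ be the variety of
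pairs $(\xi,\tau)$ such that $Z_\xi$ is smooth and $\tau$ is a tower at
$(Z_\xi,[\xi:1])$ whose $\mu$-successor is defined and has the form
$[\xi^+:1]$. It is geometrically irreducible or empty. Multiplying $\xi$ by a
nonzero scalar transports towers, and multiplies $\xi^+$ by the same scalar.

These varieties arise as follows. Let $R$ be a complete discrete valuation
ring with fraction field $K$ and residue field $\FF$ of characteristic not $2$.
Consider a smooth $Y$ of type $(r,n)$ over $K$ given by
\begin{equation}\label{eq:cone}
 Q(x,z)=Q'(x)+\epsilon bz^2,\qquad Q':R^{n+r}\to R^r,
\end{equation}
where $b$ is primitive and $\epsilon\ne0$ is a nonunit. Let $P=(p,1)$ be an
integral zero such that $B'(\bar p,\cdot)$ is onto; bars denote reduction.
Choose a complement $M$ of $Rp$, and put
\[
 \Theta=\{\eta\in\bar M:B'(\bar p,\eta)\in\FF\bar b\},\qquad
 B'(\bar p,\eta)=-\ell(\eta)\bar b,\qquad
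 \Phi=\bar Q'|_\Theta\bmod\bar b.
\]
Then $\ell$ is a nonzero linear form on $\Theta$, and $\Phi$ is the second
fundamental form of $\{\bar Q'\equiv0\bmod\bar b\}$ at $\bar p$.

The \emph{tube} is the set of points $(p+\epsilon\eta,z)\in Y(K)$ with
$\eta\in M$ and $z\in R$. The \emph{position} of such a point is
$(\bar\eta,\bar z)$. Its equation is
$2B'(p,\eta)+\epsilon Q'(\eta)+b(z^2-1)=0$, so positions with $\bar z\neq0$
lie in the group
\[
 G=\{(\eta,z)\in\Theta\times\mathbf G_{\mathrm m}:2\ell(\eta)=z^2-1\},\qquad
 (\eta,z)(\eta',z')=(\eta+z^2\eta',zz').
\]
The position of $P$ is the identity $(0,1)$.

\begin{lem}\label{lem:tube}
Let $(\xi,\tau)\in\cE_\mu(\FF)$ with $\ell(\xi)=1$, and put $f=\ell(\xi^+)$.
Let $P_1$ be a point of the tube with position $(\eta_1,z_1)\in G(\FF)$.
\begin{enumerate}
\item If $f\ne\frac12$, then $P_1$ has a $\mu$-successor in the tube with
position $(\eta_1,z_1)\cdot\sigma(\xi,\tau)$, where
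$\sigma(\xi,\tau)=(2(f-1)\xi^+,\,2f-1)$.
\item Let $P_2$ be a point of the tube with position $(\eta_2,z_2)$, where
$z_2^2\neq z_1^2$ and $\eta_2=\eta_1+\frac12(z_2^2-z_1^2)\xi$. Then the pair
$(P_1,P_2)$ has a $\mu$-successor in the tube with position
\begin{equation}\label{eq:position}
 \bigl(\eta_1+\tfrac12(z_1+z_2)(z-z_1)\xi^+,\ z\bigr),\qquad
 z=f(z_1+z_2)-z_1.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
In (1) put $z_2=z_1$; the claimed position is then \eqref{eq:position} as well.
Write $P_1=(p_1,\tilde z_1)$. The vectors $y=(\epsilon\xi',\zeta)$ with
$\xi'\in M_K$ form a complement of $KP_1$, and
\[
 B(P_1,y)=\epsilon\bigl(B'(p_1,\xi')+\tilde z_1\zeta b\bigr).
\]
We choose $u=(\epsilon\xi_0,1)$ with $\xi_0\in M$ and
$\bar\xi_0=\frac12(z_1+z_2)\xi$. In (1) we take $u$ tangent at $P_1$, which is
possible because $B'(p_1,\cdot):M\to R^r$ is onto. In (2) we take $u$ to be a
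unit multiple of $P_2-P_1$. In both cases the relevant line $\lambda$ is
spanned by $Q(u)=\epsilon b'$, where $b'=b+\epsilon Q'(\xi_0)$, and
\[
 Q(y)=\epsilon\zeta^2b'+\epsilon^2\bigl(Q'(\xi')-\zeta^2Q'(\xi_0)\bigr).
\]
So $Y_\lambda$ has the integral model
\[
 B'(p_1,\xi')+\tilde z_1\zeta b\equiv0,\qquad
 Q'(\xi')\equiv\zeta^2Q'(\xi_0)\pmod{b'}.
\]
Its special fibre is $Z_{\bar\xi_0}\simeq Z_\xi$, so the model is smooth and
$\tau$ lifts to a tower at $(Y_\lambda,u)$. The successor on $Y_\lambda$ is
$y=(\epsilon\xi',1)$ with $\bar\xi'=\frac12(z_1+z_2)\xi^+$. By the displayed
formulas, $\rho(y)=P_1+sy$ with $s\in R$ and
$\bar s=2\ell(\bar\xi')-2z_1$. This gives \eqref{eq:position}.
\end{proof}

\begin{lem}\label{lem:nonconstant}
Let $\Phi$ be nonsingular over an algebraically closed field $\FF$ of
characteristic zero. Then $\cE_\mu\neq\varnothing$. For every nonzero linear
form $\theta$ on $\Theta$, the function $\theta(\xi^+)/\theta(\xi)$ on
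$\cE_\mu$ is nonconstant.
\end{lem}

\begin{proof}
For general $\xi$ the variety $Z_\xi$ is smooth. Along $\zeta=0$ this follows
from the nonsingularity of $\Phi$, and elsewhere from generic smoothness.
We argue by induction on $r$.

Let $r=3$. Choose a general three-dimensional $\Theta_0\subset\Theta$ and a
general $\xi\in\Theta_0$. Then $\Phi|_{\Theta_0}$ is nonsingular, so
$C=Z_\xi\cap\PP(\Theta_0\oplus\FF)$ is a smooth curve. It is a tower at each of
its points $[\xi':1]$, since $Z_{\xi'}=Z_\xi$. Along this family of towers our
function is $(g\circ m_\mu)/g$, where $g=\theta(\xi')/\zeta$ is nonconstant
on $C$. As $\deg(g\circ m_\mu)=\mu^2\deg g$, the quotient is nonconstant.

Let $r\geq4$. For a general vector $\bar b$ the variety
$\{\Phi\equiv0\bmod\bar b\}$ is smooth, by the same argument as for $Z_\xi$.
It contains the smooth divisor $\{\Phi=0\}$, of dimension $n-r\geq2$. Let
$\bar p$ be a general point of this divisor, so that $\theta(\bar p)\neq0$.
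Over $R=\FF[[\epsilon]]$ take $p=\bar p+\epsilon p'+\epsilon^2p''$, where
$d\Phi_{\bar p}(p')=-\bar b$ and $p''$ is general. Then $Z_p$ is smooth over
$K$, and $\Phi(p)=-\epsilon b$ with $b$ reducing to $\bar b$. Thus $Z_p$ has
the form \eqref{eq:cone}, with type $(r-1,n-r+1)$.

The second fundamental form attached to this degeneration is nonsingular by
Lemma~\ref{lem:free}. By induction and Lemma~\ref{lem:tube}(1), the point
$[p:1]$ has successors $[p+\epsilon\eta:z]$ with infinitely many nonzero values
of $\bar z$. These give $K$-points of $\cE_\mu$ at which our function reduces
to $1/\bar z$.
\end{proof}

\begin{lem}\label{lem:dense}
In the situation of Lemma~\ref{lem:nonconstant}, define $G$ and $\sigma$ using
any nonzero linear form $\ell$. For large $j$, the products of $j$ values of
$\sigma$ are Zariski dense in $G$.
\end{lem}

\begin{proof}
Let $\Sigma_j$ be the closure of the set of these products. It is irreducible,
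and its dimension is eventually constant. For large $j$ and $g\in\Sigma_j$ we
therefore have $g\Sigma_j=\Sigma_{2j}=\Sigma_jg$. It follows that
$\Sigma_j=gH=Hg$, where $H$ is the identity component of the left stabilizer
of $\Sigma_j$. By Lemma~\ref{lem:nonconstant}, $z$ is nonconstant on $H$.

The group $G$ acts on the affine space $\{\ell=-\frac12\}$ by
$x\mapsto\eta+z^2x$. Let $x_0$ be the fixed point of a maximal torus of $H$,
and let $\Lambda\subset\ker\ell$ be its space of translations. Then
\[
 H=\{(\eta,z):\eta\in(1-z^2)x_0+\Lambda\}
\]
is the full stabilizer of $x_0+\Lambda$, which is its only closed orbit. Hence
$H$ is its own normalizer, and $\Sigma_j=H$. Each $s\in\Sigma_1$ satisfies
$sH=\Sigma_{j+1}=Hs$, so it lies in $H$. Thus all $\xi^+$ lie in
$\FF x_0+\Lambda$. They span $\Theta$ by Lemma~\ref{lem:nonconstant}, so $H=G$.
\end{proof}

\subsection{Local repair}
Assume the hypotheses of Theorem~\ref{thm:small}. A \emph{configuration} of
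length $l$ on $Y_a$ consists of the following, together with the towers that
define the successors:
\begin{itemize}
\item two chains of $l$ consecutive $(-3)$-successors starting at $P_a$, with
last points $P_1$ and $P_2$;
\item a $(-3)$-successor $P_3$ of the pair $(P_1,P_2)$;
\item a tower at the pair $(P_3,P_a)$.
\end{itemize}
The \emph{$\mu$-endpoint} of the configuration is the $\mu$-successor given by
the last tower. Note that the notion of configuration does not involve $\mu$.

\begin{prop}\label{prop:repair}
There is an integer $l$ such that, for every $\mu$, there are dense open
subschemes $\sD_i^\circ\subset\sD_i\setminus\bigcup_{j\neq i}\sD_j$ with the
following property. If $v\notin T$ and $a\in U(k_v)$ reduces into some
$\sD_i^\circ$, then $Y_a$ has a configuration of length $l$ over $k_v$ whose
$\mu$-endpoint is defined and maps into $\CC_v$.
\end{prop}

\begin{proof}
Take $a$ primitive. Then $Q_a$ has the form \eqref{eq:cone} with $z=y_i$,
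$\epsilon=a_i$, $b=b_i$ and $P=P_a$. The objects $\Theta$, $\ell$, $\Phi$, $G$
and $\cE_\mu$ depend only on $\bar a$, and form families over a dense open
subscheme of $\sD_i$. At the geometric generic point of $D_i$, rescaling the
$y_j$ by $\sqrt{a_j}$ turns \eqref{eq:prime} into a constant pair
$Y'\subset Y''$, and $\bar p$ into a generic point of $Y'$. So $\Phi$ is
nonsingular there by Lemma~\ref{lem:free}, and Lemmas~\ref{lem:nonconstant}
and~\ref{lem:dense} apply.

We spread out these lemmas and use the Lang--Weil estimates. Shrinking
$\sD_i^\circ$ allows us to assume that $\FF=\FF_v$ has large characteristic.
We obtain $j$ and $\delta>0$, independent of $\mu$, $v$ and $a$, such that:
\begin{itemize}
\item[(a)] the set $A$ of products of $j$ values of $\sigma$ on
$\cE_{-3}(\FF)$ has $|A|\geq\delta|G(\FF)|$;
\item[(b)] both $\cE_{-3}(\FF)$ and $\cE_\mu(\FF)$ have a point with
$\ell(\xi)=1$ and $f\neq0,\frac12,1$.
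\end{itemize}
For (a), restrict the dominant product map to the open set where it is smooth,
and compare the numbers of points in its source and in its fibres.

\emph{The chains.} Freiman's theorem \cite{Fr} says that if $A'$ is a finite
subset of a group and $|A'A'|<\frac32|A'|$, then $A'A'$ is a coset of a
subgroup. By (a), it applies to $A'=A^{2^e}$ for some $e$ bounded in terms of
$\delta$. So all powers of $A$ beyond a bound depending on $\delta$ contain a
coset of a subgroup of index at most $1/\delta$. Since the characteristic
exceeds $1/\delta$, this subgroup contains $\{z=1\}$. By
Lemma~\ref{lem:tube}(1), there is thus a fixed $l$ such that chains of length
$l$ reach every position $(\eta,z)\in G(\FF)$ with $z\in\Gamma$. Here $\Gamma$
is a coset of a subgroup of $\FF^\times$ of index at most $1/\delta$.

\emph{The point $P_3$.} Let $(\eta,z)\in G(\FF)$ be arbitrary, and take a point
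of $\cE_{-3}(\FF)$ as in (b). By Weil's bound for Fermat curves, we can write
$z=(f-1)z_1+fz_2$ with $z_1,z_2\in\Gamma$ and $z_1^2\neq z_2^2$. Put
\[
 \eta_1=\eta-\tfrac12(z_1+z_2)(z-z_1)\xi^+,\qquad
 \eta_2=\eta_1+\tfrac12(z_2^2-z_1^2)\xi.
\]
Since $f(z_1+z_2)=z+z_1$, both $(\eta_1,z_1)$ and $(\eta_2,z_2)$ lie in
$G(\FF)$. Choose $P_1,P_2$ with these positions. Lemma~\ref{lem:tube}(2) gives
$P_3$ with position $(\eta,z)$.

\emph{The endpoint.} Now take a point of $\cE_\mu(\FF)$ as in (b), and put
$z_3=f/(1-f)$, so that $z_3\neq0,\pm1$. Choose $P_3$ with position
$(\frac12(z_3^2-1)\xi,z_3)$. Lemma~\ref{lem:tube}(2) applies to $(P_3,P_a)$.
It gives an endpoint in the tube whose coordinate $y_i$ reduces to
$f(z_3+1)-z_3=0$. Conclude by Lemma~\ref{lem:local}.
\end{proof}

\subsection{The global argument}
\begin{proof}[Proof of Theorem~\ref{thm:small}]
We prove $(*)$. Let $\cR\to U$ be the variety of configurations of length $l$.
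This morphism is smooth, and its nonempty fibres are rational. The variety
$\cR$ is nonempty, by Proposition~\ref{prop:repair} at one large place.
So for each $v\in T$ we can choose a point of $\cR(k_v)$ above $V_v$.

Let $(C_v,c_v,\gamma_v)$ belong to its last tower. Then $\gamma_v(c_v)$ is the
distinguished point of the cover, so it maps into $V_v$. The group
$\prod_{v\in T}\Pic^0_{C_v}(k_v)$ is compact, so some positive multiples of
$(4c_v-h)_v$ are arbitrarily close to zero. Hence we can fix $\mu$ such that,
for every $v\in T$, the endpoint $\gamma_v(m_\mu(c_v))$ is defined and maps
into $V_v$. The configurations with this property form a nonempty open subset
of $\cR(k_v)$, with open image $V_v'\subset U(k_v)$.

Only now do we choose $a\in U(k)$. Take $\sD_i^\circ$ from
Proposition~\ref{prop:repair} for this $\mu$, and apply Lemma~\ref{lem:codim}
to the $V_v'$ and $\sZ=\bigcup_i(\sD_i\setminus\sD_i^\circ)$. Let $T'$ be the
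finite set of places outside $T$ where $a$ meets the boundary. The fibre
$\cR_a$ has a $k_v$-point whose endpoint maps into $V_v$ for each $v\in T$, and
one whose endpoint maps into $\CC_v$ for each $v\in T'$. These conditions are
open, and $\cR_a$ is smooth and rational. So one point of $\cR_a(k)$ satisfies
them all. Its endpoint lies in $Y_a(k)$, and maps into $\CC_v$ at every other
place by Lemma~\ref{lem:local}.
\end{proof}

\section{Large dimension}\label{sec:large}

By Proposition~\ref{prop:criterion}, Theorem~\ref{thm:large} follows from the
next statement, which is the number field analogue of the bound in \cite{KY}.

\begin{prop}\label{prop:general}
Let $Y\subset\PP^{N-1}_k$ be a smooth intersection of $r$ quadrics, with
$N\geq4r+1$. Then $Y(k)$ is dense in $Y(\A)$.
\end{prop}

\subsection{The major arcs}\label{ss:major}
In this subsection we assume only $N>3r+1$. Write $Y=\{Q=0\}$, and let
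$Q_\alpha$ be the symmetric matrix of $\alpha\cdot Q$. Fix a nontrivial
character $\psi$ of $\A/k$, and use self-dual measures. For a tuple of adeles
put $\br\beta=\prod_v\max(1,|\beta|_v)$, with maximum norms.

Fix an adelic point of $Y$ and a finite set $T$ of places containing the
archimedean ones. Choose a smooth compactly supported function
$\phi=\prod_v\phi_v\geq0$ on $\A^N$ which is a product of functions of the
separate coordinates. For $v\in T$, let $\phi_v$ be positive at a vector
representing the given point, and supported very near it. For $v\notin T$, let
$\phi_v$ be the indicator of $\OO_v^N$. Fix a place $w\notin T$ of large
residue characteristic. Let $t$ be the idele equal to $\varpi_w^{-e}$ at $w$
and to $1$ elsewhere, and put $X=|t|$ and
\[
 f(\alpha)=\sum_{y\in k^N}\phi(y/t)\psi(\alpha\cdot Q(y)),\qquad
 \alpha\in(\A/k)^r.
\]
The integral of $f$ is a weighted count of zeros of $Q$ which approximate the
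given point at $T$. It suffices to show that it is $\gg X^{N-2r}$ for
arbitrarily large $e$. Implied constants never depend on $e$.

Let $\fM\subset(\A/k)^r$ be the image of
$\{t^{-2}\beta:\br\beta\leq X^{1/4}\}$, and let $\fm$ be its complement.

\begin{lem}\label{lem:major}
We have $\int_{\fM}f\sim\mathfrak SX^{N-2r}$ with $\mathfrak S>0$.
\end{lem}

\begin{proof}
For large $X$ the set defining $\fM$ maps injectively, by the product formula.
Poisson summation gives
\[
 f(t^{-2}\beta)=X^N\sum_{m\in k^N}I(\beta,tm),\qquad
 I(\beta,x)=\int_{\A^N}\phi(y)\psi(\beta\cdot Q(y)+x\cdot y)\,dy.
\]
Let $c$ be an idele with $|c|_v=\max(1,|\beta|_v)$. As a function of $x/c$, the
integral $I(\beta,x)$ has fixed compact support at the finite places and decays
rapidly at infinity, uniformly in $\beta$. Since $|t/c|\geq X^{3/4}$, the terms
$m\neq0$ are smaller than any power of $X$. It remains to show that
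$\mathfrak S=\int_{\A^r}I(\beta,0)\,d\beta$ converges absolutely and is positive.

Every $Q_\beta$ with $\beta\neq0$ has rank at least $N-r+1$, since otherwise
its kernel would contain a singular point of $Y$. So the local factor of
$I(\beta,0)$ is $\ll\max(1,|\beta|_v)^{-(N-r+1)/2}$, with constant $1$ for
almost all $v$. As $N>3r+1$, the local integrals converge absolutely and are
$1+O(|\FF_v|^{-3/2})$ for almost all $v$. By Fourier inversion, each is the
value at $0$ of the continuous density of $Q_*(\phi_v\,dy)$. This is positive,
because $\phi_v$ is positive at a zero of $Q$ where $Q$ is a submersion.
\end{proof}

\subsection{The minor arcs}
\begin{lem}\label{lem:det}
If $r/N<s<1$, then
$\int_{k_w^r}\max(1,|\det Q_\beta|_w)^{-s}\,d\beta<\infty$.
\end{lem}

\begin{proof}
By homogeneity and resolution of singularities, it suffices to show that
$\det Q_\beta$ defines a log canonical hypersurface away from $\beta=0$.
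We claim that the determinant of any linear family of complex quadratic forms
is log canonical at each member on whose kernel the family has no nontrivial
common zero. This applies here because $Y$ is smooth.

We use induction on the dimension $c$ of the kernel, the case $c=0$ being
trivial. Up to a constant, the Taylor expansion of the determinant starts with
the determinant of the family restricted to the kernel. Restrict this further
to the span of $c$ members without common zero on the kernel. These are
linearly independent there. We obtain a form of degree $c$ in $c$ variables,
which by induction is nonzero and log canonical away from the origin. Blowing
up the origin shows that it is log canonical there too. The claim follows,
because the log canonical threshold does not increase under restriction or
under passage to the initial form \cite[\S9.5]{Laz}.
\end{proof}

For $g\in\mathrm{GL}_{2N}(\A)$ and a subspace $V\subset k^{2N}$ with Pl\"ucker
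vector $\mathbf v$, put $H_g(V)=\prod_v\|g\mathbf v\|_v$. We use maximum norms
at finite places and Euclidean norms at infinity, squared at complex places.
Put $h(g)=\max_VH_g(V)^{-1}$. We need two standard facts:
\begin{equation}\label{eq:heights}
 H_g(V\cap V')H_g(V+V')\leq H_g(V)H_g(V'),\qquad
 \sum_{z\in k^{2N}}|\Psi(gz)|\ll_\Psi h(g),
\end{equation}
where $\Psi$ is any Schwartz--Bruhat function. The second is a consequence of
the adelic form of Minkowski's second theorem \cite{BV}. Define
$n_\alpha(x,y)=(x,y+2Q_\alpha x)$ and $d_t(x,y)=(x/t,ty)$.

The proof of the next lemma uses the method of Eskin, Margulis and Mozes
\cite{EMM} in the form of \cite{BQ}. Its local step is a version of the
repulsion principle in \cite{RM}.

\begin{lem}\label{lem:moment}
Let $2r/N<s<\frac12$ and $\varepsilon>0$. For $e$ divisible by a suitable $e_0$,
\[
 \int_{(\A/k)^r}h(d_tn_\alpha)^s\,d\alpha\ll X^{sN-2r+\varepsilon}.
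\]
\end{lem}

\begin{proof}
Let $\mathbf v$ be a primitive Pl\"ucker vector of a $j$-dimensional subspace
of $k_w^{2N}$. Let $\bar V$ be the reduction of this subspace modulo $t^{-2}$;
it has $X^{2j}$ elements. For $\alpha\in\OO_w^r$, let $\Gamma_\alpha$ be the
submodule $\{y+2Q_\alpha x=0\}$ of $(\OO_w/t^{-2})^{2N}$. The theory of
elementary divisors gives
$\|d_tn_\alpha\mathbf v\|_w=X^j/|\bar V\cap\Gamma_\alpha|$. Also
\[
 |\bar V\cap\Gamma_\alpha|\,|\bar V\cap\Gamma_{\alpha'}|
 \leq|\bar V|\,|\Gamma_\alpha\cap\Gamma_{\alpha'}|,
\]
and therefore
\[
 \|d_tn_\alpha\mathbf v\|_w\,\|d_tn_{\alpha'}\mathbf v\|_w
 \geq\max\bigl(X^{-2N},|\det Q_{\alpha-\alpha'}|_w\bigr).
\]
Choose $\alpha'$ to minimize the norm, and apply Lemma~\ref{lem:det} with
exponent $s/2$. We get
\begin{equation}\label{eq:contract}
 \int_{\OO_w^r}\|d_tn_\alpha\mathbf v\|_w^{-s}\,d\alpha\leq CX^{sN-2r},
\end{equation}
with $C$ independent of $\mathbf v$ and $e$.

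Let $t_0,X_0$ correspond to $e_0$. For $u\in\OO_w^r$, the element $d_{t_0}n_u$
changes heights by a factor at most $\Lambda=X_0^{2N}$. Fix
$0<\eta<\Lambda^{-2}$. Put $\varphi_g(V)=\eta^{j(2N-j)}/H_g(V)$, where
$j=\dim V$, and $\tilde h(g)=\max_V\varphi_g(V)\asymp h(g)$. If neither of
$V,V'$ contains the other, then
$\varphi_g(V)\varphi_g(V')\leq\eta^2\tilde h(g)^2$ by \eqref{eq:heights}.
So the subspaces with $\varphi_g(V)\geq\Lambda^{-2}\tilde h(g)$ form a chain,
and there are at most $2N+1$ of them. For each $u$, one of them attains the
maximum defining $\tilde h(d_{t_0}n_ug)$. By \eqref{eq:contract},
\[
 \int_{\OO_w^r}\tilde h(d_{t_0}n_ug)^s\,du
 \leq(2N+1)CX_0^{sN-2r}\,\tilde h(g)^s.
\]
Take $e_0$ with $(2N+1)C\leq X_0^\varepsilon$, and iterate $e/e_0$ times, using
$n_ud_{t_0}=d_{t_0}n_{u/t_0^2}$. Finally put $g=n_\alpha$ and integrate over
the compact group $(\A/k)^r$, on which $\tilde h(n_\alpha)$ is bounded.
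\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:general}]
Put $\Psi(x,x')=\int\phi(y+x)\phi(y)\psi(x'\cdot y)\,dy$. Differencing,
Poisson summation and \eqref{eq:heights} give
\[
 |f(\alpha)|^2\leq X^N\sum_{z\in k^{2N}}|\Psi(d_tn_\alpha z)|
 \ll X^Nh(d_tn_\alpha).
\]
We claim that $h(d_tn_\alpha)\ll X^{N-1/4}$ on $\fm$. We have
$H_{n_\alpha}(V)\gg1$ for all $V$. Moreover $d_t$ multiplies each Pl\"ucker
coordinate by some $t^i$ with $i>-N$, except for the coordinate
$x_1\wedge\dots\wedge x_N$. Hence $H_{d_tn_\alpha}(V)\gg X^{1-N}$ unless $V$ is
the graph of a matrix $-2A$ over $k$. In that case
\[
 H_{d_tn_\alpha}(V)\gg X^{-N}\br{t^2(Q_\alpha-A)}
 \gg X^{-N}\br{t^2(\alpha-\xi)}\geq X^{1/4-N},
\]
where $\xi\in k^r$ is the image of $A$ under a fixed left inverse of
$\alpha\mapsto Q_\alpha$. This proves the claim. By Lemma~\ref{lem:moment},
\[
 \int_{\fm}|f|\ll X^{N/2}X^{(N-1/4)(1/2-s)}X^{sN-2r+\varepsilon}
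 =o(X^{N-2r})
\]
for small $\varepsilon$. Lemma~\ref{lem:major} completes the proof.
\end{proof}

\section{Hyperplane arrangements}\label{sec:hyp}

By Proposition~\ref{prop:criterion}, Theorem~\ref{thm:hyp} follows from the
next statement.

\begin{prop}\label{prop:diagonal}
Let $r\geq4$ and $N\geq(4-\frac1{200})r$. Suppose that any $r$ of
$b_1,\dots,b_N\in k^r$ are independent, and let $Y=\{\sum_ib_iy_i^2=0\}$.
Then $Y(k)$ is dense in $Y(\A)$.
\end{prop}

By Proposition~\ref{prop:general} we may assume $N\leq4r$. We keep the notation
of \S\ref{ss:major}, and must show that $\int_{\fm}f=o(X^{N-2r})$. Writing
$\phi(y)=\prod_i\phi_i(y_i)$, we have
\[
 f(\alpha)=\prod_if_i(b_i\cdot\alpha),\qquad
 f_i(\beta)=\sum_{y\in k}\phi_i(y/t)\psi(\beta y^2).
\]
For $\beta\in\A/k$ put $q(\beta)=\min_{\xi\in k}\br{t^2(\beta-\xi)}$.
Extend the $b_i$ to $4r$ vectors, any $r$ of which are independent. Choose
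$w,w_1,\dots,w_4$ to be distinct odd places outside $T$, at which $\psi$ is
unramified and the matrix $(b_i)$ is integral with unit maximal minors.

\subsection{Theta functions}
We use the Weil representation $\omega$ of the metaplectic cover of
$\SL_2(\A)$ \cite{Weil}. The theta function
$\theta_i(g)=\sum_{y\in k}(\omega(g)\phi_i)(y)$ is genuine and left invariant
under $\SL_2(k)$. It is right invariant under a compact open subgroup which
contains $K_v=\SL_2(\OO_v)$ for $v=w,w_1,\dots,w_4$. Let $n(\beta)$ be the
upper unipotent element, and let $m$ be a lift at $w$ of
$\operatorname{diag}(t^{-1},t)$. Then
$f_i(\beta)=X^{1/2}\theta_i(n(\beta)m)$, up to a constant of modulus one which
we suppress.

Put $\hgt(g)=\max_{0\neq\xi\in k^2}\prod_v|\xi g|_v^{-1}$. By reduction theory
$\hgt\gg1$, and $\theta_i$ and each of its archimedean derivatives is
$O(\hgt^{1/2})$. Taking rows $(1,-\xi)$ shows that
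$\hgt(n(\beta)m)=X/q(\beta)$ for large $X$.

For $L\in2^{\mathbf Z}$, let $\chi_L$ be the right convolution of the indicator
of $\{L\leq\hgt<2L\}$ with a fixed smooth compactly supported probability
density on $\SL_2(k\otimes_\QQ\mathbf R)$. The functions
$F_{i,L}=L^{-1/2}\chi_L\theta_i$ are bounded uniformly in $L$, and so is each of
their archimedean derivatives. With $u_{i,L}(\beta)=F_{i,L}(n(\beta)m)$ we have
\begin{equation}\label{eq:dyadic}
 f_i=X^{1/2}\sum_{1\ll L\ll X}L^{1/2}u_{i,L},\qquad
 q\asymp X/L\ \text{ on the support of }u_{i,L}.
\end{equation}
Write $\Delta_xu(\beta)=u(\beta+x)\overline{u(\beta)}$.

\begin{lem}\label{lem:mixing}
Let $u=u_{i,L}$ and $x_j\in k_{w_j}$. Then, uniformly in $L$,
\[
 \Bigl|\int_{\A/k}\Delta_{x_1}\Delta_{x_2}\Delta_{x_3}\Delta_{x_4}u\Bigr|
 \ll\sum_{j=1}^4\br{x_j}^{-2^{3-j}}+X^{-3/4}\prod_{j=1}^4\br{x_j}.
\]
\end{lem}

\begin{proof}
Groups act on functions by right translation, and $\SL_2(k)\backslash\SL_2(\A)$
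has volume one. Let $v$ be one of our five places, and let $x\in k_v$. The
bound $1/9$ towards the Ramanujan conjecture \cite{KS} has the following
standard consequence. If $F$ is a $K_v$-invariant $L^2$ function on this
quotient, then
\begin{equation}\label{eq:gap}
 \br{n(x)F,F}=\Bigl|\int F\Bigr|^2+O\bigl(\br x^{-3/4}\|F\|_2^2\bigr).
\end{equation}

For a genuine $K_v$-invariant $F$ we claim that
$\br{n(x)F,F}\ll\br x^{-1/2}\|F\|_2^2$. Both this coefficient and the Gauss
integral $\int_{\OO_v}\psi(xy^2)\,dy$ are values at $n(x)$ of genuine
bi-$K_v$-invariant functions. So they are proportional on each sphere
$|x|_v=|\FF_v|^j$ with $j\geq1$. Let $E_j$ be the projection which averages over
$n(\varpi_v^{-j}\OO_v)$. The norms $\|E_jF\|_2$ are nonincreasing. For odd $j$
the Gauss integral has mean zero on the sphere, so
$\|E_jF\|_2^2=\|E_{j-1}F\|_2^2/|\FF_v|$. On the $j$-th sphere the Gauss integral
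is invariant under translation by $\varpi_v^{1-j}\OO_v$. Hence
\[
 |\br{n(x)F,F}|=|\br{n(x)E_{j-1}F,E_{j-1}F}|
 \leq|\FF_v|^{-(j-1)/2}\|F\|_2^2,
\]
which proves the claim.

Put $F^{(0)}=F_{i,L}$ and
$F^{(j)}=(n(x_j)F^{(j-1)})\overline{F^{(j-1)}}$. Elements at distinct places
commute. So our integrand is $F^{(4)}(n(\beta)m)$, and $F^{(j-1)}$ is
$K_{w_j}$-invariant. For $j\geq1$ the function $F^{(j)}$ descends to
$\SL_2(\A)$. The claim and \eqref{eq:gap} give
\[
 \Bigl|\int F^{(1)}\Bigr|\ll\br{x_1}^{-1/2},\qquad
 \Bigl|\int F^{(j)}\Bigr|\ll\Bigl|\int F^{(j-1)}\Bigr|^2+\br{x_j}^{-1/2}
 \quad(j\geq2).
\]
Thus $\int F^{(4)}$ is bounded by the sum in the statement.

It remains to treat $F=F^{(4)}-\int F^{(4)}$. Put
$F'=\int_{\OO_w}n(x)mF\,dx$, so that
\[
 \int_{\A/k}F(n(\beta)m)\,d\beta=\int_{\A/k}F'(n(\beta))\,d\beta.
\]
By \eqref{eq:gap} we have
$\|F'\|_2^2\ll\int_{\OO_w}\br{t^2x}^{-3/4}dx\ll X^{-3/2}$, and the same bound
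holds for each archimedean derivative of $F'$. The function $mF$ is invariant
under the lower triangular subgroup of $K_w$, so $F'$ is invariant under an
Iwahori subgroup at $w$. At $w_j$ it is invariant under
$K_{w_j}\cap n(x_j)K_{w_j}n(-x_j)$, which has index $O(\br{x_j}^2)$. Sobolev's
inequality therefore gives $F'\ll X^{-3/4}\prod_j\br{x_j}$ on the fixed compact
set $n(\A/k)$.
\end{proof}

\subsection{Two estimates}
The first estimate saves a power of $X$ proportional to the number of
equations. Put $\kappa=\lfloor r/4\rfloor$.

\begin{lem}\label{lem:cs}
Uniformly in $L_1,\dots,L_N$,
\[
 \int_{(\A/k)^r}\prod_{i=1}^Nu_{i,L_i}(b_i\cdot\alpha)\,d\alpha
 \ll X^{-\kappa/48}.
\]
\end{lem}

\begin{proof}
Write $u_i=u_{i,L_i}$, and put $u_i=1$ for $N<i\leq4r$. Divide
$I=\{1,\dots,4\kappa\}$ into four sets $I_1,\dots,I_4$ of size $\kappa$, and the
other indices into four sets $J_1,\dots,J_4$ of size $r-\kappa$. Let
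$\mathcal B_j\subset k_{w_j}$ be a ball about $0$ of radius
$H_j\asymp X^{2^j/48}$, and put
\[
 M_j=\{h\in\mathcal B_j^r:b_i\cdot h=0\text{ for }i\in J_j\}.
\]
Since the minors are units, $h\mapsto(b_i\cdot h)_{i\in I_l}$ is an isomorphism
of compact groups $M_j\to\mathcal B_j^\kappa$ for every $l$. Let $\EE_j$ denote
the average over $h_j\in M_j$. For a function $Z\geq0$ of $h_1,\dots,h_4$ put
\[
 \cM(Z)=\Bigl(\EE_1\bigl(\EE_2(\EE_3(\EE_4Z)^{1/2})^{1/2}\bigr)^{1/2}\Bigr)^{1/2}.
\]

The factors indexed by $J_1$ are bounded and invariant under $M_1$. Translating
$\alpha$ by $M_1$ and applying Cauchy--Schwarz removes them, and replaces every
other $u_i$ by $\Delta_{b_i\cdot h_1}u_i$. Repeat this with $J_2,J_3,J_4$. The
remaining forms $b_i\cdot\alpha$, $i\in I$, are independent, so the last
integral factors. Our integral is therefore $\ll\cM(\prod_{i\in I}z_i)$, where
by Lemma~\ref{lem:mixing}
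\[
 z_i=\Bigl|\int\Delta_{b_i\cdot h_1}\cdots\Delta_{b_i\cdot h_4}u_i\Bigr|
 \ll\sum_j\br{b_i\cdot h_j}^{-2^{3-j}}+X^{-1/8}.
\]
The functional $\cM$ is monotone and subadditive, and
$\prod_{i\in I}z_i\leq\sum_l\prod_{i\in I_l}z_i^4$. By the isomorphisms above,
$\cM(\prod_{i\in I_l}z_i^4)=\prod_{i\in I_l}\cM(z_i^4)$. Finally, the mean of
$\br x^{-2}$ on $\mathcal B_j$ is $O(H_j^{-1})$, so
\[
 \cM(z_i^4)\ll\sum_jH_j^{-2^{-j}}+X^{-1/32}\ll X^{-1/48}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:measure}
Let $I\subset\{1,\dots,N\}$ and $1\leq R_i\ll X$. The set of
$\alpha\in(\A/k)^r$ with $q(b_i\cdot\alpha)\leq R_i$ for all $i\in I$ has measure
\[
 \ll X^\varepsilon\Bigl(\prod_{i\in I}(R_i/X)^2+X^{-2r}\prod_{i\in I}R_i\Bigr).
\]
\end{lem}

\begin{proof}
Let $c$ run over the ideles whose components are nonnegative powers of
$\varpi_v^{-1}$ at finite places and of $2$ at infinite places. Fix a
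Schwartz--Bruhat function $\Psi\geq0$ on $\A$ with compactly supported Fourier
transform. We take $\Psi\geq1$ on the adeles which are integral at the finite
places and have modulus at most $2$ at infinity. The indicator of $\{q\leq R\}$
is then at most
\[
 g_R(\beta)=\sum_{|c|\leq R}\ \sum_{\xi\in k}\Psi(t^2(\beta-\xi)/c),
 \qquad\text{and}\qquad
 \widehat g_R(x)=X^{-2}\sum_{|c|\leq R}|c|\,\widehat\Psi(cx/t^2)
\]
for $x\in k$. Only $O(X^2)$ of these coefficients are nonzero. We have
$\widehat g_R(0)\ll R^2X^{\varepsilon-2}$. For $x\neq0$ the divisor bound shows
that only $O(X^\varepsilon)$ ideles $c$ contribute, so
$\widehat g_R(x)\ll RX^{\varepsilon-2}$.

The measure is at most $\sum\prod_i|\widehat g_{R_i}(x_i)|$, summed over
$x\in k^I$ with $\sum x_ib_i=0$. The term $x=0$ gives the first term of the
bound. Any other $x$ has support $J$ of size greater than $r$, and is
determined by $|J|-r$ of its coordinates. So $O(X^{2(|J|-r)})$ vectors with
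support $J$ contribute, each $\ll X^{\varepsilon-2|J|}\prod_{i\in J}R_i$.
\end{proof}

\subsection{The minor arcs}
\begin{proof}[Proof of Proposition~\ref{prop:diagonal}]
By \eqref{eq:dyadic}, $f$ is a sum of $O((\log X)^N)$ terms
\[
 f_{\mathbf L}(\alpha)=X^{N/2}\,\Pi\prod_iu_{i,L_i}(b_i\cdot\alpha),\qquad
 \Pi=(L_1\cdots L_N)^{1/2}.
\]
Suppose first that $\Pi\leq X^{\kappa/96}$. On $\fM$ we have
$q(b_i\cdot\alpha)\ll X^{1/4}$ for all $i$, so $f_{\mathbf L}$ vanishes there
when $X$ is large. Lemma~\ref{lem:cs} then gives
$\int_{\fm}f_{\mathbf L}\ll X^{N/2-\kappa/96}$.

Now suppose that $\Pi>X^{\kappa/96}$, and order the indices so that
$L_1\geq\dots\geq L_N$. Since $b_1,\dots,b_r$ is a basis, we have
$\prod_{i\leq r}q(b_i\cdot\alpha)\gg X^{1/4}$ on $\fm$. We may therefore assume
$X/L_N\gg X^{1/(4r)}$. Apply Lemma~\ref{lem:measure} to the first
$\nu=\lceil N/2\rceil-1$ indices, with $R_i\asymp X/L_i$. The ordering gives
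\[
 \prod_{i\leq\nu}L_i^2\geq\Pi^{4\nu/N}\geq\Pi^{2-4/N},\qquad
 \prod_{i\leq\nu}\frac X{L_i}\ll\prod_{i<N}\Bigl(\frac X{L_i}\Bigr)^{1/2}.
\]
Consequently
\[
 \int_{\fm}|f_{\mathbf L}|
 \ll X^{N/2-(1-4/N)\kappa/96+\varepsilon}+X^{N-2r-1/(8r)+\varepsilon}.
\]

It follows that $\int_{\fm}f=o(X^{N-2r})$, provided that
\[
 (1-4/N)\,\kappa/96>(4r-N)/2.
\]
For $N=4r$ this holds because $\kappa\geq1$. If $N<4r$, then $r\geq200$,
$N\geq799$ and $\kappa\geq\frac{197}{800}r$. The left side then exceeds
$r/400$, and the right side is at most $r/400$. Together with
Lemma~\ref{lem:major}, this proves the proposition and Theorem~\ref{thm:hyp}.
\end{proof}

\end{document}
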